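\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\mc}{\mathcal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Smooth blow-up solutions for the defocusing generalized Boussinesq equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that real Schwartz solutions of the defocusing generalized Boussinesq equation $u_{tt}-\Delta u+\Delta^2u=\Delta(u^p)$ on $\R^d$ can blow up in finite time whenever $d\ge5$ and $p>\frac{d+2}{d-4}$ is odd. This covers \emph{every} odd power in dimensions $d\ge8$, including the cubic one, and all but five of the energy-supercritical pairs $(d,p)$ with $d\geq5$. The singularity is of type II, forms at a point or on a sphere, and is modelled on a smooth self-similar implosion for $u_{tt}=\Delta(u^p)$. We obtain the profiles by shooting across a resonant sonic point. The non-degeneracy that this requires is deduced from the Blaschke condition, so there are no exceptional exponents and no computer assistance.
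\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is singularity formation for the defocusing generalized Boussinesq equation
\begin{equation}\label{eq:B}
u_{tt}-\Delta u+\Delta^2u=\Delta(u^p)\,,\qquad u:\R^d\times[0,T)\to\R\,,
\end{equation}
with $p\ge3$ an odd integer. The equation conserves the coercive energy
\[
\int_{\R^d}\frac12\Big(\big||\nabla|^{-1}u_t\big|^2+|\nabla u|^2+u^2\Big)+\frac{u^{p+1}}{p+1}\,.
\]
Up to the lower order term $\Delta u$, it has the scaling of the nonlinear Schr\"odinger equation, and it is energy-supercritical when $p>\frac{d+2}{d-2}$. By Duhamel's formula it is locally well-posed in $H^{M+1}\times H^{M-1}$ for $M>d/2$, and a solution continues for as long as $u$ stays bounded.

\subsection{Background}

\subsubsection{The Boussinesq equation}

The Cauchy problem in one dimension was studied by Bona and Sachs \cite{BS} and by Linares \cite{Li}. Global existence below the energy space, in the defocusing case, is treated by Farah and Wang \cite{FW}. In higher dimensions, Chen, Guo and Shao \cite{CGS} developed the energy-subcritical theory, including scattering for large radial data in the defocusing case. With a focusing nonlinearity, blow-up follows from concavity arguments \cite{Liu,CGS}. These arguments give nothing for \eqref{eq:B}. To our knowledge, no blow-up solution of \eqref{eq:B} has been published, in any dimension or for any power.

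\subsubsection{Implosion and defocusing blow-up}

Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS2} proved that the defocusing supercritical Schr\"odinger equation can blow up, for some pairs $(d,p)$ with $d\ge5$. Their solutions follow smooth self-similar implosions of the compressible Euler equations \cite{MRRS1}. Shao, Wei and Zhang \cite{SWZ1} used relativistic implosions to treat the complex-valued wave equation; see also Buckmaster and Chen \cite{BC}. Very recently, blow-up was obtained for the Schr\"odinger equation in dimensions three and four \cite{BCGS}, and for the real-valued wave equation \cite{CIP,SWZ2}.

A smooth implosion has to cross a sonic point, and it does so only for special values of the similarity exponent. In \cite{MRRS1} such values are found under the condition that a Stokes-type constant is non-zero, which is checked numerically. Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG} reached every adiabatic exponent in three dimensions, using computer-assisted barriers. The underlying behaviour of analytic invariant curves near a saddle-node was analysed by Kristiansen and Szmolyan \cite{KS}.

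The Euler profiles are tied to these models through the modulus and phase of a complex field. Equation \eqref{eq:B} is real and has no gauge symmetry. We address two questions:
\begin{enumerate}
\item Can smooth, localized solutions of \eqref{eq:B} blow up?
\item Can the required profiles be found for a whole explicit range of $(d,p)$, without checking a condition for each pair?
\end{enumerate}

\subsection{Main results}

\begin{theorem}\label{th:main}
Let $d\ge5$ and let $p>\frac{d+2}{d-4}$ be an odd integer. There exist $T>0$ and real Schwartz initial data whose solution of \eqref{eq:B} remains Schwartz on $[0,T)$ and satisfies $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$.
\end{theorem}

To describe the singularity, let $n$ be an integer with
\begin{equation}\label{eq:n}
4+\frac6{p-1}<n\le(p+1)^2\,,\qquad\text{and put}\qquad m=\frac2{p-1}\,,\quad \la_*=\sqrt{\frac{n+m}{1+m}}\,.
\end{equation}
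The condition on $n$ is equivalent to $2<\la_*<p$. Given $\la\in[1,\la_*)$, we write
\begin{equation}\label{eq:par}
b=1/\la\,,\qquad a=m(1-b)\,,\qquad\kappa=\la-1\,,\qquad\mu=1+(m+1)\kappa\,.
\end{equation}
Let $\mathbb H=(\R^n\times[0,\infty))\setminus\{(0,0)\}$. A function on $\mathbb H$ has \emph{degree} $\nu$ if $F(\theta^bx,\theta s)=\theta^\nu F(x,s)$ for all $\theta>0$.

\begin{theorem}\label{th:profile}
Assume \eqref{eq:n}. There is a sequence of exponents $\la\in(2,\la_*)$, converging to $\la_*$, for each of which
\begin{equation}\label{eq:W}
\p_s^2u_0=\Delta(u_0^p)
\end{equation}
has a positive radial solution $u_0$ of degree $-a$ that is real analytic on $\mathbb H$.
\end{theorem}

For $n\le d$, define $x=x(X)\in\R^n$ for $X\in\R^d$ as follows. If $n=d$, then $x=X$. If $n<d$, write $X=(X',X'')\in\R^{d-n+1}\times\R^{n-1}$ and set $x=(|X'|-1,X'')$. Thus $\Sigma=\{x=0\}$ is a point or a sphere of dimension $d-n$.

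\begin{theorem}\label{th:precise}
Assume \eqref{eq:n} and $n\le d$, and let $\la,u_0$ be given by Theorem \ref{th:profile}. There is a real solution of \eqref{eq:B} on some interval $[0,T)$, Schwartz at each time, which extends smoothly to $t=T$ outside $\Sigma$ and satisfies
\[
u(X,t)=(1+o(1))\,u_0(x,T-t)\qquad\text{as }(x,t)\to(0,T)\,.
\]
\end{theorem}

\begin{remark}
The solution grows like $(T-t)^{-a}$. Since $\la>2$, we have $a>\frac1{p-1}$, so this is faster than the rate given by scaling.
\end{remark}

\begin{remark}
Theorem \ref{th:main} covers $p\ge9$ for $d=5$, $p\ge5$ for $d=6,7$, and $p\ge3$ for $d\ge8$. We do not treat $d=3,4$, nor the pairs $(5,3)$, $(5,5)$, $(5,7)$, $(6,3)$, $(7,3)$. We make no claim about stability.
\end{remark}

\subsection{The self-similar phase portrait}\label{ss:phase}

Let $s=T-t$ and $r=|x|$. The propagation speed of \eqref{eq:W} is $c$, where $c^2=pu_0^{p-1}$. We look for solutions with
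\begin{equation}\label{eq:ansatz}
c^2=\frac{b^2r^2}{s^2}S(\xi)\,,\qquad \xi=\log\frac r{s^b}\,,\qquad\text{and set}\qquad G=1+\frac{S'}{2S}\,,\quad z=1-S\,.
\end{equation}
Then $r\p_r\log u_0=mG$ and $s\p_s\log u_0=-mb(\kappa+G)$. Differentiating once more,
\[
\p_s^2u_0=\frac{mb^2u_0}{s^2}\big(G'+h(G)\big)\,,\qquad \Delta(u_0^p)=\frac{mc^2u_0}{r^2}\big(G'+q(G)\big)\,,
\]
where
\[
h(G)=(\kappa+G)(\mu+mG)\,,\qquad q(G)=G\big(n-2+(m+2)G\big)\,.
\]
So \eqref{eq:W} becomes the autonomous system
\begin{equation}\label{eq:sys}
z'=2(1-z)(1-G)\,,\qquad zG'=N(z,G)\,,
\end{equation}
with
\begin{equation}\label{eq:N}
N=\Pi(G)-zq(G)=(1-z)\Pi(G)-zh(G)\,,\qquad \Pi=q-h=2G^2+\big(n-3-(2m+1)\kappa\big)G-\kappa\mu\,.
\end{equation}
In the region $G<1$, $z<1$, trajectories are graphs that solve
\begin{equation}\label{eq:graph}
2z(1-z)(1-G)\,G_z=N(z,G)\,.
\end{equation}
A direct computation gives
\begin{equation}\label{eq:zstar}
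N(z,1)=(n+m)(z_*-z)\,,\qquad z_*=1-\la^2/\la_*^2\in(0,1)\,.
\end{equation}
Since $\Pi(0)\le0<\Pi(1)$ and $n\geq5$, the roots of $\Pi$ satisfy $G_2<0\le G_1<1$, with $G_1=0$ only for $\la=1$. We define
\[
k(\la)=\frac{G_1-G_2}{1-G_1}>0\,.
\]
As $kz_*=2(G_1-G_2)(1-G_2)/(n+m)$ is analytic and positive at $\la_*$, the function $k$ is strictly increasing near $\la_*$, and it is comparable to $1/z_*$ there.

Four points of the $(z,G)$ plane matter. The point $P_0=(-\infty,0)$ corresponds to $r=0$, and $P_\infty=(1,-\kappa)$ corresponds to $s=0$. The sonic point $P_1=(0,G_1)$ is a node with exponent $k$. Finally, $P_*=(z_*,1)$ is a saddle, which merges with $P_1$ as $\la\to\la_*$.

\subsection{Selection of a smooth profile}

We need a trajectory that starts at $P_0$, is analytic at $P_1$, passes below $P_*$ and ends at $P_\infty$. We follow two curves into $P_1$: the curve $G_-$ issued from $P_0$, and the separatrix $G_+$ of $P_*$. Each differs from the analytic solution at $P_1$ by a term $C_\pm|z|^k$. The goal is to have $C_-=0$ and $C_+>0$.

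As in \cite{MRRS1,BCG}, we shoot between consecutive integer values of $k$. This succeeds on any interval of the form $j\le k\le j+2$, $j\in\N$, on which $G_+$ is never analytic at $P_1$.

To find such intervals, we measure the failure of analyticity by the monodromy of $G_+$ in the complex $z$ plane. This point of view is standard for unfolded saddle-nodes \cite{RT,Kl}. We show that the monodromy is a bounded holomorphic function of $1/z_*$ on a half-plane. If it had a zero in each interval, the Blaschke condition would force it to vanish identically. By analytic continuation, $G_+$ would then be analytic for all $\la$, which we rule out by an explicit computation at $\la=1$. This use of the Blaschke condition appears to be new. It requires no information about the Stokes constant at $\la_*$.

\subsection{From the profile to the Boussinesq equation}

The function $\Delta^2u_0$ has degree $-a-4b$, while the terms of \eqref{eq:W} have degree $-a-2$. So dispersion is of lower order exactly when $\la>2$. We correct $u_0$ to infinite order, and then solve \eqref{eq:B} backwards from the singular time, with estimates that may lose any fixed power of $s$. This scheme, including the use of logarithmic corrections, follows Shao, Wei and Zhang \cite{SWZ1}. We prove all the statements that we need.

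\subsection{Outline}

Section \ref{sec:local} constructs $G_\pm$ and describes them at the sonic point. Section \ref{sec:sep} shows that $G_+$ is rarely analytic. Section \ref{sec:profile} continues the profile to $P_\infty$ and proves Theorem \ref{th:profile}. Section \ref{sec:linear} inverts the linearized operator. Section \ref{sec:blowup} builds the approximate solution and proves Theorems \ref{th:precise} and \ref{th:main}. Appendix \ref{sec:aux} contains a normal form and an energy estimate.

\section{Trajectories reaching the sonic point}\label{sec:local}

\subsection{The curves issued from $P_0$ and $P_*$}

\begin{lemma}\label{lem:inner}
For $\la\in(1,\la_*)$, equation \eqref{eq:graph} has a solution $G_-:(-\infty,0)\to(0,G_1)$, analytic in $(z,\la)$, with $G_-\to G_1$ as $z\to0$. Along it, $e^{2\xi}S$ extends to a positive analytic function of $e^{2\xi}$ near $0$.
\end{lemma}

\begin{proof}
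In the variable $v=1/S$, system \eqref{eq:sys} reads
\[
v'=2v(1-G)\,,\qquad G'=\frac{vh(G)-q(G)}{1-v}\,.
\]
The origin is a saddle with eigenvalues $2$ and $2-n$. Its unstable manifold is a graph $G=\frac{\kappa\mu}nv+O(v^2)$, analytic in $(v,\la)$. On it $v'=2v(1+O(v))$, so $v$ is an analytic function of $e^{2\xi}$ with a simple zero at $0$. We let $G_-$ be the branch with $v>0$.

For $z<0$ we have $N(z,0)=-\kappa\mu<0$ and $N(z,G_1)=-zq(G_1)>0$. Hence $G_z>0$ on $G=0$ and $G_z<0$ on $G=G_1$, and $G_-$ stays between these lines up to $z=0$. In the variable $\tau=-\log|z|$, equation \eqref{eq:graph} is
\begin{equation}\label{eq:tau}
G_\tau=-\frac{\Pi(G)}{2(1-G)}+O(e^{-\tau})\,.
\end{equation}
Since $\Pi<0$ on $[0,G_1)$, we get $G_-\to G_1$.
\end{proof}

\begin{lemma}\label{lem:sep}
For $\la\in[1,\la_*)$ there is exactly one solution $G_+<1$ of \eqref{eq:graph} that tends to $1$ as $z\uparrow z_*$. It is defined on $(0,z_*)$, is analytic in $(z,\la)$, satisfies $G_1<G_+<1$, and tends to $G_1$ as $z\to0$.
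\end{lemma}

\begin{proof}
Consider the field $\dot z=2z(1-z)(1-G)$, $\dot G=N$. Its Jacobian at $P_*$ has determinant $-2z_*(1-z_*)(n+m)<0$, so $P_*$ is a saddle. The first row of the Jacobian shows that the stable direction has positive slope. Thus exactly one branch of the stable manifold lies in $\{z<z_*,\ G<1\}$, and it depends analytically on $\la$.

For $0\le z<z_*$ we have $N(z,1)>0$ and $N(z,G_1)\le0$. So the backward orbit stays in $G_1<G<1$, away from $G=1$, and $z$ decreases to $0$ along it. The convergence to $G_1$ follows from \eqref{eq:tau}, since $\Pi>0$ on $(G_1,1]$.
\end{proof}

\subsection{Expansion around $P_1$}

Near $P_1$, equation \eqref{eq:graph} has the form $zG_z=F(z,G,\la)$, with $F=0$ and $F_G=k$ at $P_1$. Fix $\la_0\in[1,\la_*)$. By Lemma \ref{lem:normal} there is a coordinate $Y(z,G,\la)$, analytic for $\la$ near $\la_0$, with $Y=0$ and $Y_G=1$ at $P_1$, in which
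\begin{equation}\label{eq:normal}
zY_z=kY+\rho(\la)z^j\,.
\end{equation}
Here $j=k(\la_0)$ if $k(\la_0)\in\N$. Otherwise $\rho\equiv0$, and the terms containing $\rho$ below are absent.

If $k\notin\N$, the solutions on either side of $z=0$ are
\[
Y=\frac{\rho}{j-k}z^j+C|z|^k\,.
\]
Exactly one solution $G_{\rm an}$ is analytic at $P_1$, namely the one with $C=0$. Any other satisfies $G-G_{\rm an}=(C+o(1))|z|^k$, so $C$ does not depend on the choice of coordinate. We write $C_\pm(\la)$ for the coefficients of $G_\pm$.

If $k=j$, the solutions are $Y=\rho z^j\log|z|+Cz^j$. They are all analytic if $\rho=0$, and none is analytic if $\rho\neq0$.

\begin{proposition}\label{prop:beta}
The functions $\beta_\pm=C_\pm\sin(\pi k)$ extend analytically in $\la$, to $(1,\la_*)$ for $\beta_-$ and to $[1,\la_*)$ for $\beta_+$. The curve $G_+$ is analytic at $z=0$ if and only if $\beta_+=0$. Moreover,
\begin{equation}\label{eq:parity}
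\beta_-=(-1)^j\beta_+\qquad\text{whenever }k=j\in\N\,.
\end{equation}
\end{proposition}

\begin{proof}
The node attracts as $|z|$ decreases. So there is $z_0>0$ such that, for all $\la$ near $\la_0$, the curves $G_\pm$ lie in the domain of $Y$ for $|z|\le z_0$. Let $Y_\pm(\la)$ be their values at $\pm z_0$. These are analytic in $\la$, and
\[
\beta_\pm=z_0^{-k}\Big(Y_\pm\sin(\pi k)-\rho\,(\pm z_0)^j\,\frac{\sin(\pi k)}{j-k}\Big)\,.
\]
This expression is analytic. At $k=j$ it gives $\beta_-=\pi\rho$ and $\beta_+=(-1)^j\pi\rho$. The remaining claims follow from the description of the solutions above.
\end{proof}

\section{The separatrix is rarely analytic}\label{sec:sep}

The aim of this section is the following statement.

\begin{proposition}\label{prop:rare}
There are arbitrarily large even integers $j$ such that $\beta_+$ has no zero on the interval of exponents $\la$, close to $\la_*$, where $j\le k\le j+2$.
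\end{proposition}

We first work at $\la=1$, and then near $\la_*$.

\subsection{The endpoint $\la=1$}

\begin{lemma}\label{lem:one}
The function $\beta_+$ does not vanish identically.
\end{lemma}

\begin{proof}
At $\la=1$ we have $\kappa=0$, $G_1=0$ and $k=\frac{n-3}2$, and $G\equiv0$ is a solution. If $n$ is even, then $k\notin\N$ and $G_{\rm an}=0<G_+$. Hence $\beta_+(1)\ne0$.

Now let $n=2j+3$ with $j\ge1$, and suppose that $\beta_+\equiv0$. Then, for $\la$ near $1$, the curve $G_+$ is $Y=C(\la)z^j$, with $C=z_0^{-j}Y_+$ analytic. So $G_+$ is jointly analytic near $(z,\la)=(0,1)$. We write \eqref{eq:graph} as
\begin{equation}\label{eq:graph2}
z(1-G)G_z=\frac12\Pi(G)-\frac{z\,h(G)}{2(1-z)}\,.
\end{equation}
At $\la=1$ we have $\Pi=2G(G+j)$ and $h=G(1+mG)$. Since $G_+>0$, it follows that $G_+=\omega z^j+O(z^{j+1})$ with $\omega>0$. We derive two incompatible bounds on $\omega$.

\textbf{Lower bound.} Let $g=\p_\la G_+|_{\la=1}=\sum g_iz^i$. Differentiate \eqref{eq:graph2} in $\la$ and multiply by $1-z$. This gives
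\[
(1-z)(zg_z-jg)+\frac12+\frac z2\,g=\omega z^j\Big((j+2)g_0-m-\frac12\Big)+O(z^{j+1})\,.
\]
Comparing coefficients,
\[
g_0=\frac1{2j}\,,\qquad (j-i)g_i=\Big(j-i+\frac32\Big)g_{i-1}\quad(0<i<j)\,,\qquad \frac32\,g_{j-1}=\omega\Big(\frac1j-m\Big)\,.
\]
Therefore
\[
\omega(1-jm)=\frac34\prod_{l=1}^{j-1}\Big(1+\frac3{2l}\Big)\,.
\]
This forces $m<1/j$. For $j\geq2$, the product is at least $\frac52\prod_{l=2}^{j-1}\frac{l+1}l=\frac{5j}4$. Hence
\begin{equation}\label{eq:lower}
\omega>\frac34\quad\text{if }j=1\,,\qquad \omega>\frac{15j}{16}\quad\text{if }j\ge2\,.
\end{equation}

\textbf{Upper bound.} At $\la=1$, put $\Upsilon=z^{-j}G_+(1+G_+/j)^{-j-1}$, so that $\Upsilon(0)=\omega$. By \eqref{eq:graph2} and $jm<1$,
\[
(\log\Upsilon)_z=-\frac{j(1+mG_+)}{2(1-z)(j+G_+)}\ge-\frac1{2(1-z)}\,.
\]
We integrate up to $z_*=\frac{2j+2}{2j+3+m}$, where $G_+=1$, and obtain
\[
\omega\le\Big(1+\frac1j\Big)^{-j-1}\Big(1+\frac{1+m}{2j+2}\Big)^j\sqrt{\frac{2j+3+m}{1+m}}\,.
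\]
For $j=1$ the right side is $\frac1{16}(5+m)^{3/2}(1+m)^{-1/2}$. This decreases on $0\le m\le1$, so it is at most $5^{3/2}/16<\frac34$. For $j\ge2$ the three factors are at most $e^{-1}$, $e^{1/2}$ and $\sqrt{2j+3}$. Hence $\omega\le\sqrt{(2j+3)/e}<\frac{15j}{16}$. In both cases \eqref{eq:lower} is contradicted.
\end{proof}

\subsection{The limit $\la\to\la_*$}

We now take $\eps=z_*$ as the parameter and allow it to be complex, with $\la=\la_*\sqrt{1-\eps}$.

\begin{lemma}\label{lem:J}
There exist $L>0$ and a bounded holomorphic function $J$ on $\{\eps:\mathrm{Re}(1/\eps)>L\}$ such that, for real $\eps\in(0,1/L)$, we have $J(\eps)=0$ if and only if $G_+$ is analytic at $z=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: reduction.} Set $G=1-(\eps-z)W$. By \eqref{eq:zstar}, $N=(\eps-z)\widetilde N$, where
\[
\widetilde N=n+m-N_G(z,1)W+\tfrac12N_{GG}(z,1)(\eps-z)W^2\,.
\]
Equation \eqref{eq:graph} becomes
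\[
z(\eps-z)W_z=\Phi(z,W,\eps):=zW-\frac{\widetilde N}{2(1-z)W}\,.
\]
At $z=\eps=0$ we have $\Phi=\frac12\big(\Pi'(1)-\frac{n+m}W\big)$, with $\Pi'(1)=2(1-G_2)>0$. This vanishes at some $W_0>0$, where its derivative is some $\alpha>0$. Choose $\delta\in(0,W_0)$ and then $r_0>0$ so that
\begin{equation}\label{eq:Phi}
|\Phi_W-\alpha|\le\frac\alpha4\,,\qquad|\Phi(z,W_0,\eps)|\le\frac{\alpha\delta}4
\end{equation}
for all complex $|z|,|\eps|\le r_0$ and all $W$ in the disc $\mathbb D=\{|W-W_0|\le\delta\}$.

Introduce a complex time $\tau$ by $z=\eps/(1-e^{-\eps\tau})$. Then $dz/d\tau=z(\eps-z)$, and the equation is
\begin{equation}\label{eq:Wtau}
W_\tau=\Phi(z(\tau),W,\eps)\,.
\end{equation}
The poles of $z(\tau)$ form the set $Z=\frac{2\pi i}\eps\mathbb Z$, and $|z|\le C(|\eps|+\mathrm{dist}(\tau,Z)^{-1})$. Fix $R$ large and $L\ge R$. Then $|z|,|\eps|\le r_0$ whenever $\mathrm{Re}(1/\eps)>L$ and $\mathrm{dist}(\tau,Z)\ge R/2$.

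\textbf{Step 2: definition of $J$.} Call a polygonal path \emph{admissible} if it stays at distance at least $R/2$ from $Z$ and its direction is always of the form $-e^{i\vartheta}$ with $|\vartheta|\le\pi/4$. By \eqref{eq:Phi}, along such a path
\[
\frac d{d\ell}|W-W_0|\le-\alpha\delta\Big(\frac1{\sqrt2}-\frac12\Big)<0\qquad\text{on }\p\mathbb D\,,
\]
where $\ell$ is arc length. So $\mathbb D$ is invariant. Also, the distance between two solutions in $\mathbb D$ decays at a rate of at least $\alpha(\frac1{\sqrt2}-\frac14)$. Hence an admissible path coming from $\mathrm{Re}\,\tau=+\infty$ carries exactly one solution with values in $\mathbb D$. It is the uniform limit of the solutions that start from $W_0$ farther and farther out.

Let $\gamma_\pm$ run along the real axis from $+\infty$ to $R$, then straight to $\pm iR$, then straight to $-R$, and then along the real axis to $-\infty$. Every non-zero point of $Z$ has imaginary part of modulus at least $2\pi L$, so both paths are admissible. Let $W_\pm$ be their solutions, and define
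\[
J(\eps)=W_+(-R)-W_-(-R)\,.
\]
The paths do not depend on $\eps$. So $J$ is holomorphic, as a uniform limit of holomorphic functions, and $|J|\le2\delta$.

\textbf{Step 3: real $\eps$.} Let $\Omega$ be the closed region between $\gamma_+$ and $\gamma_-+2\pi i/\eps$. On its midline $\mathrm{Im}\,\tau=\pi/\eps$, the variable $z$ runs through $(0,\eps)$. The solution $W$ with values in $\mathbb D$ on this line is real, by uniqueness. It gives a solution $G<1$ that tends to $1$ as $z\to\eps$, which must be $G_+$.

Each point of $\Omega$ is the endpoint of an admissible path in $\Omega$ that begins along the midline. Such paths are graphs of $1$-Lipschitz functions of $\mathrm{Re}\,\tau$. The vertical sections of $\Omega$ are intervals, so two such paths with the same endpoint are homotopic through their convex combinations. By the monodromy theorem, $W$ continues holomorphically to $\Omega$, with values in $\mathbb D$. By uniqueness and the periodicity of $z(\tau)$, its boundary values are $W_+(\tau)$ and $W_-(\tau-2\pi i/\eps)$.

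The map $\tau\mapsto z$ sends the far left part of $\Omega$ onto a punctured neighbourhood of $z=0$, identifying the two boundary lines. If $J(\eps)=0$, then $W_+=W_-$ on $(-\infty,-R]$. So $W$ is a bounded, single-valued holomorphic function of $z$ on this punctured neighbourhood, and $G_+$ is analytic at $0$. Conversely, if $G_+$ is analytic at $0$, then $W_+=W_-$ far to the left. Both solve \eqref{eq:Wtau} on $(-\infty,-R]$, so $J(\eps)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rare}]
Suppose the statement fails. Then, for every large $j\in4\N$, the function $J$ has a real zero $\eps_j$ with $j\le k\le j+2$. These zeros are distinct. Since $k$ is comparable to $1/\eps$, we have $\sum\eps_j=\infty$.

If a bounded holomorphic function on a half-plane $\mathrm{Re}\,\zeta>L$ is not identically zero, its real zeros $\zeta_j\ge L+1$ satisfy the Blaschke condition $\sum1/\zeta_j<\infty$ \cite[Chapter II]{Ga}. Hence $J\equiv0$. By Lemma \ref{lem:J} and Proposition \ref{prop:beta}, $\beta_+$ vanishes near $\la_*$, and therefore on all of $[1,\la_*)$. This contradicts Lemma \ref{lem:one}.
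\end{proof}

\section{Beyond the sonic point and proof of Theorem \ref{th:profile}}\label{sec:profile}

\begin{proposition}\label{prop:outer}
Let $\la$ be close to $\la_*$. Let $G$ be a solution of \eqref{eq:graph} with $G\to G_1$ as $z\downarrow0$ and $G<G_+$ for small $z>0$. Then $G$ extends to $(0,1)$, with $\inf G>-\infty$ and $\sup G<1$. Along it, $S=\zeta^2A(\zeta)$, where $\zeta=e^{-\la\xi}$ and $A$ is analytic and positive near $\zeta=0$.
\end{proposition}

\begin{proof}
Put $\underline G=\min(G_2,-\kappa)$. We claim that
\begin{equation}\label{eq:pos}
\mu+m\underline G>0\,.
\end{equation}
First, $\mu-m\kappa=\la>0$. Second, $G_2=-\kappa\mu/(2G_1)$, so $\mu+mG_2>0$ is equivalent to $m\kappa<2G_1$. At $\la_*$, where $G_1=1$, this is the assumption $\la_*<p$. The claim follows by continuity.

Thus $h(\underline G)\le0\le\Pi(\underline G)$, and \eqref{eq:N} gives $N(z,\underline G)\ge0$ on $[0,1]$. So $G$ stays above $\underline G$. It also stays below $G_+$ on $(0,z_*)$. It does not tend to $P_*$, by the uniqueness in Lemma \ref{lem:sep}. For $z_*<z\le1$ we have $N(z,1)<0$, so $G$ decreases whenever it is close to $1$. Hence $G$ extends to $(0,1)$, with $\underline G\le G\le\sup G<1$.

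As $S'=-2S(1-G)$, the limit $z\to1$ corresponds to $\xi\to\infty$, and $S$ decays exponentially. By \eqref{eq:sys},
\[
(\kappa+G)'=-(\mu+mG)(\kappa+G)+O(S)\,.
\]
So \eqref{eq:pos} shows that $\kappa+G$ also decays exponentially. Define $A=e^{2\la\xi}S$ and $B=e^{\la\xi}(\kappa+G)$. Then
\[
A'=2(\kappa+G)A\,,\qquad B'=-m(\kappa+G)B+O(e^{-\la\xi}A)\,.
\]
Hence $A$ has a positive limit and $B$ has a finite limit. In the variable $\zeta$, system \eqref{eq:sys} reads
\[
\la A_\zeta=-2AB\,,\qquad \la(1-\zeta^2A)B_\zeta=mB^2+\la\zeta AB-A\,q(\zeta B-\kappa)\,.
\]
This system is analytic and regular at $\zeta=0$, so $A$ is analytic there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:profile}]
Let $j$ be a large even integer given by Proposition \ref{prop:rare}. Then $\la>2$ on the corresponding interval, and $\beta_+$ has a constant sign on it. By \eqref{eq:parity}, $\beta_-$ has that sign at $k=j$ and at $k=j+2$, and the opposite sign at $k=j+1$. So $\beta_-$ has a zero with $k\in(j,j+1)$ and another with $k\in(j+1,j+2)$.

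The factor $\sin(\pi k)$ has opposite signs on these two intervals. At one of the two zeros we therefore have
\[
C_-=0\,,\qquad C_+>0\,.
\]
For this $\la$, the curve $G_-$ coincides with $G_{\rm an}$ and continues analytically through $P_1$. The continuation lies below $G_+$ for small $z>0$, so Proposition \ref{prop:outer} applies to it.

We obtain an analytic solution $G$ on $(-\infty,1)$, with $1-G$ bounded above and below by positive constants. Solving $S'=-2S(1-G(1-S))$ with $S(0)=1$ gives a positive analytic function $S$ on $\R$, and \eqref{eq:ansatz} defines $u_0$. Near $r=0$ we have $c^2=b^2s^{2b-2}e^{2\xi}S$, which is analytic and positive by Lemma \ref{lem:inner}. Near $s=0$ we have $c^2=b^2r^{-2\kappa}A(sr^{-\la})$, which is analytic and positive by Proposition \ref{prop:outer}. Letting $j\to\infty$ gives the sequence of exponents.
\end{proof}

\section{The linearized operator}\label{sec:linear}

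From now on we fix $\la$ and $u_0$ as above, normalized so that the sonic point is at $r=s^b$. The function $\varrho=u_0^{-1/a}$ is positive, analytic and of degree $1$ on $\mathbb H$, so it is comparable to $s+r^\la$.

Let $\mc H^\nu$ be the space of finite sums of terms
\[
Y(x)\,(\log\varrho)^j\,F(x,s)\,,
\]
where $Y$ is a homogeneous polynomial of some degree $l$, $j\ge0$ is an integer, and $F$ is radial, real analytic on $\mathbb H$ and of degree $\nu-lb$. Degrees add under multiplication. The derivative $\p_s$ lowers them by $1$, and $\p_{x_i}$ lowers them by $b$. The linearization of \eqref{eq:W} at $u_0$ is
\[
\mc Lw=w_{ss}-\Delta(c^2w)\,.
\]

\begin{proposition}\label{prop:onto}
For every $\nu\in\R$, the map $\mc L:\mc H^\nu\to\mc H^{\nu-2}$ is onto.
\end{proposition}

\begin{proof}
Every polynomial is a sum of terms $|x|^{2i}Y$ with $Y$ homogeneous and harmonic. If such a $Y$ has degree $l$ and $w$ is radial, then $\mc L(Yw)$ equals $Y$ times the same operator applied to $w$, with the radial Laplacian of dimension $n+2l$. So it suffices to treat radial functions in an arbitrary dimension $n'\ge n$, with the same coefficient $c(r,s)$.

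Let $F$ be radial, analytic and of degree $-2$. We will find radial analytic solutions $w_\sigma$ of degree $\sigma$ to
\begin{equation}\label{eq:sigma}
\mc Lw_\sigma=\varrho^\sigma F
\end{equation}
that are meromorphic in $\sigma\in\mathbb C$. By this we mean that, near each $\sigma_0$, the function $(\sigma-\sigma_0)^i\varrho^{-\sigma}w_\sigma$ is jointly analytic for some $i$. This is enough. Indeed, the constant term in the Laurent expansion of $\p_\sigma^jw_\sigma$ at $\sigma=\nu$ has real part in $\mc H^\nu$, and $\mc L$ maps it to $(\log\varrho)^j\varrho^\nu F$.

Write $w_\sigma=s^\sigma\phi(y)$ with $y=r/s^b$. Evaluated at $s=1$, equation \eqref{eq:sigma} is
\begin{equation}\label{eq:phi}
(by\p_y-\sigma+1)(by\p_y-\sigma)\phi-\Delta_y(c^2\phi)=\varrho^\sigma F\,.
\end{equation}
The coefficient of $\phi''$ is $b^2y^2z$. On $(0,\infty)$ it vanishes only at $y=1$, and the zero is simple. We examine the three special points.

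\emph{The point $y=0$.} This is a regular singular point with exponents $0$ and $2-n'$. Power series in $y^2$ give a particular solution, and a homogeneous solution $\phi_0$ with $\phi_0(0)=1$. Both are entire in $\sigma$.

\emph{The point $y=1$.} This is also a regular singular point. The coefficient of $\phi'$ depends on $\sigma$ only through the term $-2b\sigma y$. So the $i$-th Taylor coefficient of $\phi$ is obtained by dividing by a constant multiple of $i(i+\alpha_0+\alpha_1\sigma)$, with $\alpha_1\ne0$. For $\sigma$ in a compact set, only finitely many of these divisors can vanish, and the others are comparable to $i^2$. The Frobenius method gives a particular solution, and a homogeneous solution $\phi_1$ with $\phi_1(1)=1$. Both are analytic at $y=1$ and meromorphic in $\sigma$.

\emph{The point $y=\infty$.} Write $w_\sigma=r^{\la\sigma}\tilde\phi(\zeta)$ with $\zeta=sr^{-\la}$. The equation for $\tilde\phi$ has analytic coefficients and source, and its leading coefficient is $1-\zeta^2A(\zeta)$. So $\zeta=0$ is an ordinary point, and every solution extends analytically to $s=0$.

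It remains to match the two particular solutions at $y=\frac12$ by adding multiples of $\phi_0$ and $\phi_1$. By Cramer's rule this can be done meromorphically, unless the Wronskian of $\phi_0$ and $\phi_1$ vanishes for all $\sigma$.

Suppose that it does. Then, for arbitrarily negative real $\sigma$, there is a smooth solution $w\not\equiv0$ of $\mc Lw=0$, of degree $\sigma$, on the region $r\le s^b$. Put $\psi=c^2w$, so that $(c^{-2}\psi)_{ss}=\Delta\psi$, and define
\[
e=c^{-2}\big(\psi_s^2+s^{-2}\psi^2\big)+|\nabla\psi|^2\,,\qquad I(s)=\int_{r\le s^b}e\,.
\]
By homogeneity, $|s^i\p_s^ic^{-2}|\le Cc^{-2}$ on this region for $i=1,2$. The boundary moves with speed $bs^{b-1}$, which is the value of $c$ there. Hence
\[
I'(s)\ge-\frac Cs\,I(s)+\int_{r=s^b}\big(ce+2\psi_s\psi_r\big)\ge-\frac Cs\,I(s)\,,
\]
with $C$ independent of $\sigma$. On the other hand, $I(s)=s^{2\sigma+C'}I(1)$, with $I(1)>0$ and $C'$ independent of $\sigma$. So $2\sigma\ge-C-C'$, a contradiction.
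\end{proof}

\section{Construction of the blow-up solution}\label{sec:blowup}

On functions of $x=x(X)$, the Laplacian of $\R^d$ acts as
\[
D=\Delta_x+\frac{d-n}{1+x_1}\p_{x_1}\,.
\]
So, in the variable $s=T-t$, equation \eqref{eq:B} reads $\mc N(u)=0$, where
\[
\mc N(u)=u_{ss}+D^2u-Du-D(u^p)\,.
\]
Let $K=\{|x|\le\frac12,\ 0\le s\le1\}$. Let $\mc S^\nu$ be the class of smooth functions on $K\setminus\{0\}$ such that
\[
|\p_s^i\p_x^\alpha g|\le C_{i,\alpha}\,\varrho^{\nu-i-b|\alpha|}\qquad\text{for all }i,\alpha\,.
\]
Then $\mc H^\nu\subset\mc S^{\nu'}$ for $\nu'<\nu$. The intersection $\mc S^\infty$ of these classes consists of the smooth functions on $K$ that vanish to infinite order at $(0,0)$. Since $\la>2$, we have
\[
\eta:=\min(b,\,2-4b)>0\,.
\]

\subsection{An approximate solution}

\begin{proposition}\label{prop:approx}
There is a real function $\mathbf U$, smooth on $(\R^n\times[0,1])\setminus\{0\}$ and supported in $K$, such that $\mathbf U-u_0\in\mc S^{-a+\eta/2}$. The error $E=\mc N(\mathbf U)$ is smooth on $\R^n\times[0,1]$ and vanishes to infinite order on $\{s=0\}$.
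\end{proposition}

\begin{proof}
\textbf{Step 1: expansion at the singular point.} Say that $g$ has \emph{order} $\nu$ if, for every $\nu'$, it is the sum of an element of $\mc S^{\nu'}$ and finitely many elements of spaces $\mc H^{\nu''}$ with $\nu''\ge\nu$. By Taylor expansion, $(1+x_1)^{-1}$ has order $0$. So $D$ lowers the order by $2b$, while $D-\Delta_x$ lowers it only by $b$. Recall also that $c^2$ has degree $2b-2$.

We construct $U_j=u_0+v_1+\dots+v_j$ with the following properties. Each $v_i$ is a finite sum of elements of spaces $\mc H^\nu$ with $\nu\ge-a+i\eta$, and $\mc N(U_j)$ has order $-a-2+(j+1)\eta$. For $j=0$ this holds by \eqref{eq:W} and the definition of $\eta$.

Given $U_j$, let $g$ be the sum of the terms of $\mc N(U_j)$ of degree less than $-a-2+(j+2)\eta$. By Proposition \ref{prop:onto} we can solve $\mc Lv=-g$, with all degrees of $v$ at least $-a+(j+1)\eta$. We have
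\[
\mc N(U_j+v)-\mc N(U_j)-\mc Lv=D^2v-Dv-(D-\Delta_x)(c^2v)-D\big((U_j+v)^p-U_j^p-pu_0^{p-1}v\big)\,.
\]
Each term on the right has order $-a-2+(j+2)\eta$. So we may take $v_{j+1}=v$.

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\delta_j\to0$ fast enough, the Borel sum
\[
U=u_0+\sum_{j\ge1}\chi(\varrho/\delta_j)\,v_j
\]
satisfies $U-U_j\in\mc S^{-a+(j+1/2)\eta}$ for all $j\ge0$. Hence $\mc N(U)\in\mc S^\infty$. Put $\widetilde U=\chi(4|x|)U$. Then $\widetilde E=\mc N(\widetilde U)$ is supported in $K$, and it still belongs to $\mc S^\infty$.

\textbf{Step 2: expansion at the final time.} For $x\ne0$, we look for a formal series $v=\sum_{i\ge2}s^i\varphi_i(x)$ such that
\[
v_{ss}=-\widetilde E-D^2v+Dv+D\big((\widetilde U+v)^p-\widetilde U^p\big)\,.
\]
The coefficient of $s^i$ determines $\varphi_{i+2}$ from $\varphi_2,\dots,\varphi_i$. The Taylor coefficients of $\widetilde U$ at $s=0$, and their derivatives, grow at most like powers of $1/|x|$. Those of $\widetilde E$ vanish to infinite order at $x=0$. By induction, each $\varphi_i$ is smooth, is supported in $|x|\le\frac12$, and vanishes to infinite order at $x=0$.

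A second Borel sum $v=\sum\chi(s/\delta_i')s^i\varphi_i$ defines an element of $\mc S^\infty$ with this Taylor series. Put $\mathbf U=\widetilde U+v$. Then $E=\mc N(\mathbf U)$ lies in $\mc S^\infty$, so it is smooth. All its derivatives vanish at $s=0$, $x\ne0$, and hence on all of $\{s=0\}$.
\end{proof}

\subsection{Solving backwards from the singular time}

We now view $\mathbf U$ and $E$ as functions on $\R^d\times(0,1]$. They are smooth and compactly supported in $X$, and $\|E(s)\|_{H^M}=O(s^\ell)$ for all $M,\ell$. Define
\[
V=1+p\,\mathbf U^{p-1}\,.
\]
Near $(0,0)$, $\mathbf U$ is comparable to $\varrho^{-a}$ and $|\mathbf U_s|\le C\varrho^{-a-1}$. Away from that point, $\mathbf U$ is smooth up to $s=0$. Since $p$ is odd and $a(p-1)<2$, we obtain
\begin{equation}\label{eq:V}
1\le V\le Cs^{-2}\,,\qquad|V_s|\le\frac Cs\,V\,,\qquad\|V(s)\|_{W^{M,\infty}}\le C_Ms^{-C_M}\quad\text{for all }M\,.
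\end{equation}
Write $\mc X_M=H^{M+1}\times H^{M-1}$ and $\mc P_Vw=w_{ss}+\Delta^2w-\Delta(Vw)$. By Lemma \ref{lem:energy}, the propagator $\mc U(s,s')$ of $\mc P_V$ satisfies
\begin{equation}\label{eq:prop}
\|\mc U(s,s')\|_{\mc X_M\to\mc X_M}\le C_M(s')^{-C_M}\,,\qquad0<s'\le s\le1\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:precise}]
\textbf{Existence.} The function $u=\mathbf U+w$ solves \eqref{eq:B} if
\begin{equation}\label{eq:duhamel}
(w,w_s)(s)=\int_0^s\mc U(s,s')\big(0,\ \Delta Q(w)-E\big)(s')\,ds'\,,\qquad Q(w)=(\mathbf U+w)^p-\mathbf U^p-p\mathbf U^{p-1}w\,.
\end{equation}
Fix $M>d/2$, so that $H^{M+1}$ is an algebra. After enlarging $C_M$, for $w,\tilde w$ in the unit ball of $H^{M+1}$ we have
\[
\|\Delta Q(w)-\Delta Q(\tilde w)\|_{H^{M-1}}\le C_Ms^{-C_M}\big(\|w\|_{H^{M+1}}+\|\tilde w\|_{H^{M+1}}\big)\|w-\tilde w\|_{H^{M+1}}\,.
\]
Fix $\ell>2C_M$ and consider the unit ball for the norm $\sup_{0<s\le T}s^{-\ell}\|(w,w_s)(s)\|_{\mc X_M}$. By \eqref{eq:prop}, the right side of \eqref{eq:duhamel} is Lipschitz on this ball with constant $O(T^{\ell-2C_M+1})$. Its value at $w=0$ has norm $O(T)$. So for small $T$ it is a contraction of the ball, and it has a real fixed point $w$.

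\textbf{Smoothness.} For larger $M$ and $\ell$, the same argument gives a solution on a shorter interval. By uniqueness it coincides with $w$ there. The bound $\|\Delta(u^p)\|_{H^{M-1}}\le C\|u\|_{L^\infty}^{p-1}\|u\|_{H^{M+1}}$ propagates the additional regularity up to $s=T$. Hence
\begin{equation}\label{eq:flat}
\|(w,w_s)(s)\|_{\mc X_M}=O(s^\ell)\quad\text{on }(0,T]\text{, for all }M,\ell\,.
\end{equation}
By the equation, all derivatives of $w$ in $s$ obey the same bounds.

\textbf{Decay.} We have $\mc P_{\widetilde V}w=-E$, where $\widetilde V=1+p\int_0^1(\mathbf U+\theta w)^{p-1}d\theta$. By \eqref{eq:flat}, $\widetilde V$ also satisfies \eqref{eq:V} on $(0,T]$. We show by induction on $j$ that $\langle X\rangle^jw$ satisfies \eqref{eq:flat}.

For $0<\delta<1$ let $\theta_\delta=\langle X\rangle^j\langle\delta X\rangle^{-j}$. This weight is bounded. Its derivatives of positive order are $O(\langle X\rangle^{j-1})$, uniformly in $\delta$. In the identity
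\[
\mc P_{\widetilde V}(\theta_\delta w)=-\theta_\delta E+[\mc P_{\widetilde V},\theta_\delta]w\,,
\]
the commutator contains only such derivatives. By the induction hypothesis, the right side is therefore $O(s^\ell)$ in every $H^M$, uniformly in $\delta$. For fixed $\delta$, the function $\theta_\delta w$ satisfies \eqref{eq:flat}, so it is given by Duhamel's formula from $s=0$. Lemma \ref{lem:energy} now yields \eqref{eq:flat} for $\theta_\delta w$, uniformly in $\delta$. Letting $\delta\to0$ completes the induction.

\textbf{Conclusion.} With $s=T-t$, the function $u=\mathbf U+w$ solves \eqref{eq:B} on $[0,T)$, and $u,u_t$ are Schwartz at each time. Outside $\Sigma$, both $\mathbf U$ and $w$ are smooth up to $s=0$. Finally, $u-u_0=O(\varrho^{-a+\eta/2})+O(1)$ and $u_0=\varrho^{-a}$, which gives the stated asymptotics.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The hypothesis on $p$ is equivalent to $d>4+\frac6{p-1}$. Let $n$ be the smallest integer greater than $4+\frac6{p-1}$. Then $n\le d$ and $n\le8<(p+1)^2$, so Theorem \ref{th:precise} applies. On $\Sigma$, the resulting solution equals $(1+o(1))\,u_0(0,1)\,(T-t)^{-a}$, which tends to infinity.
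\end{proof}

\appendix

\section{Auxiliary lemmas}\label{sec:aux}

The first lemma is a version of the Poincar\'e--Dulac theorem with a parameter (cf.\ \cite[Section 5]{IY}).

\begin{lemma}\label{lem:normal}
Let $F(z,g,\la)$ be real analytic near $(0,0,\la_0)$, with $F(0,0,\la)=0$, $F_g(0,0,\la)=k(\la)$ and $k(\la_0)>0$. There is a real analytic function $Y(z,g,\la)$, with $Y=0$ and $Y_g=1$ at $z=g=0$, that transforms $zg_z=F$ into \eqref{eq:normal}.
\end{lemma}

\begin{proof}
Order the monomials $z^iY^l$ by total degree, and then by increasing $i$. Replacing $Y$ by $Y+\alpha z^iY^l$ changes the coefficient of $z^iY^l$ in the equation by $\alpha(i+(l-1)k)$, and otherwise affects only later monomials. At $\la_0$, the factor $i+(l-1)k$ vanishes only for $Y$, and for $z^j$ if $k(\la_0)=j\in\N$. So, for any $L$, finitely many substitutions, analytic in $\la$, bring the equation to the form \eqref{eq:normal} up to terms of order $L$.

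Let $\Psi^\tau$ be the flow of the resulting vector field in the complex variables $(z,Y)$, with $\dot z=z$. Let $\Psi_0^\tau$ be the flow of the field given by \eqref{eq:normal}. Near the origin, $\Psi^{-\tau}$ tends to $0$ like $e^{-c\tau}$. By its explicit formula, $\Psi_0^\tau$ has derivative $O(e^{C\tau})$ on the unit ball. The exponents $c,C>0$ do not depend on $L$. Hence
\[
\frac d{d\tau}\,\Psi_0^\tau\circ\Psi^{-\tau}=O(e^{(C-cL)\tau})\,.
\]
For large $L$, the maps $\Psi_0^\tau\circ\Psi^{-\tau}$ converge as $\tau\to\infty$, uniformly for complex $(z,Y,\la)$ near $(0,0,\la_0)$. The limit is analytic, is real on real arguments, preserves $z$, is tangent to the identity and conjugates the two flows.
\end{proof}

\begin{lemma}\label{lem:energy}
If $V$ satisfies \eqref{eq:V} on $(0,T]$ with $T\le1$, then the propagator of $\mc P_V$ satisfies \eqref{eq:prop} on that interval, for every integer $M\geq0$.
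\end{lemma}

\begin{proof}
Put $\Lambda=1-\Delta$. For $s>0$, the equation $\mc P_Vw=0$ is a bounded perturbation of $w_{ss}+\Lambda^2w=0$ on $\mc X_M$, so the propagator exists. The equation $\mc P_Vw=g$ can be written as
\[
\Lambda^{-1}w_{ss}+(\Lambda+V)w=2w+\Lambda^{-1}\big((V-1)w+g\big)\,.
\]
Define
\[
\mc E=\|w_s\|_{H^{-1}}^2+\|w\|_{H^1}^2+\int Vw^2\,.
\]
By \eqref{eq:V}, we have $\|(V-1)w\|_{L^2}\le Cs^{-1}\mc E^{1/2}$ and $\int|V_s|w^2\le Cs^{-1}\mc E$. Pairing the equation with $w_s$ gives
\begin{equation}\label{eq:E}
\frac d{ds}\mc E^{1/2}\le\frac Cs\,\mc E^{1/2}+\|g\|_{H^{-1}}\,.
\end{equation}
Also, $\mc E^{1/2}$ lies between $\|(w,w_s)\|_{\mc X_0}$ and $Cs^{-1}\|(w,w_s)\|_{\mc X_0}$. This proves \eqref{eq:prop} for $M=0$.

If $\mc P_Vw=0$ and $|\alpha|=M\ge1$, then $\mc P_V\p^\alpha w=\Delta[\p^\alpha,V]w$, and
\[
\|\Delta[\p^\alpha,V]w\|_{H^{-1}}\le C\|V\|_{W^{M+1,\infty}}\|w\|_{H^M}\,.
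\]
The last factor is controlled by the estimate in $\mc X_{M-1}$. Applying \eqref{eq:E} to $\p^\alpha w$, we obtain \eqref{eq:prop} by induction on $M$.
\end{proof}

\end{document}
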